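\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hfkhat}{\widehat{\mathit{HFK}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\diag}{\operatorname{diag}}

\title{Fixed-point-free knots and minimal twisting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every genus, the fixed-point-free, strongly quasipositive, hyperbolic fibered knots without essential Conway spheres whose fractional Dehn twist coefficient is as small as possible. They form four explicit families of closed 3-braids. The proof converts the absence of fixed points, which can be read from knot Floer homology, into a convexity property of a Reeb flow, and then finds a braid axis among the periodic orbits of the monodromy.
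\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We determine which fixed-point-free, strongly quasipositive knots without essential Conway spheres are extremal for Gabai's bound on twisting. The bound \cite{gabai-problems} says that if the fractional Dehn twist coefficient $c(K)$ of a hyperbolic fibered knot $K\subset S^3$ of genus $g$ is nonzero, then
\[ |c(K)|\geq \frac{1}{4g-2}. \]
Following Baldwin and Sivek \cite{bs-traces}, we call a fibered knot \emph{fixed-point-free} if
\[ \dim\hfkhat(K,g-1;\Z/2\Z)=1. \]
All nontrivial L-space knots \cite{osz-lens,hedden-watson} and all prime positive braid knots \cite{cheng} are fixed-point-free and strongly quasipositive. The answer is given by the 3-braids
\begin{equation}\label{eqn:braids}
\beta(a_1,\dots,a_b)=(\sigma_1\sigma_2)^6\cdot\sigma_2^{-1}\sigma_1^{a_1}\cdots\sigma_2^{-1}\sigma_1^{a_b},
\end{equation}
where $b\geq 1$ and the $a_i$ are nonnegative integers, not all zero.

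\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a hyperbolic, strongly quasipositive, fixed-point-free knot of genus $g$ with no essential Conway sphere. Then $c(K)=\frac{1}{4g-2}$ if and only if $K$ is the closure of a braid $\beta(a_1,\dots,a_b)$ with $b\leq 4$. For all other such knots, $c(K)\geq\frac{1}{4g-4}$.
\end{theorem}

These braids are conjugate to positive braids with $12-b+\sum a_i=2g+2$ crossings, so the theorem leaves only $O(g^3)$ extremal knots of genus $g$.

Earlier classifications of fixed-point-free monodromies take place in small genus. Baldwin, Hu, and Sivek \cite{bhs} showed that a hyperbolic knot with the knot Floer homology of $T(2,5)$ would have a monodromy without fixed points, and Farber, Reinoso, and Wang \cite{frw} ruled such knots out using train tracks. That analysis depends on the hyperelliptic involution in genus two, as does its recent application to spherical braids \cite{bs-spherical}. The work closest to ours is that of Schmalian--Sivek \cite{ss} and Guo \cite{guo}. They observed that the invariant foliations of an extremal knot are orientable, and used this to study lens space surgeries on knots of genus at most five. We use the same observation, but our argument is insensitive to the genus and does not require an L-space surgery.

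We do not enumerate the extremal knots which have essential Conway spheres. They exist and can have large braid index (Remark \ref{rmk:trees}). What we prove about them is that, unless they already appear in \eqref{eqn:braids}, one of their essential Conway spheres contains an orbit of period two (Theorem \ref{thm:dichotomy}). We also make no claim about extremal monodromies that have fixed points.

\subsection{Proof outline}
Suppose that $c(K)=\frac1{4g-2}$, and let $\psi$ be the pseudo-Anosov representative of the monodromy. Its invariant foliations have no interior singularities, and $\psi$ reverses their orientations. We approximate the suspension flow of $\psi$ by a Reeb flow on the tight 3-sphere which has $K$ as an orbit. The central computation is that the unstable direction makes exactly one half turn per period, when measured against a global trivialization of the contact structure. As a result, the Conley--Zehnder index of a short orbit is equal to its period.

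Since $\psi$ has no fixed points, every orbit then has index at least $2$. The finite energy foliations of Hofer, Wysocki, and Zehnder \cite{hwz-foliations} take a simple form for such flows. Either some orbit of index $2$ bounds a pair of disks transverse to the flow, or some orbit of index $3$ is the binding of an open book whose pages are disks transverse to the flow.

In the first case each disk meets $K$ twice, so together they form a Conway sphere, and we use the branched double cover of $K$ to show that it is essential. In the second case the binding links $K$ three times, so $K$ is a closed 3-braid. Fried's theory of cross sections then determines the fractional Dehn twist coefficient of this braid, and the Burau representation translates the absence of fixed points into the inequality $b\leq4$.

\subsection{Other applications}
Orbits of period two are counted by a coefficient of the symmetrized Alexander polynomial, so the hypothesis on Conway spheres can sometimes be dropped.

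\begin{corollary}\label{cor:alexander}
Let $K$ be a hyperbolic, strongly quasipositive, fixed-point-free knot of genus $g$ with $c(K)=\frac1{4g-2}$. Then the coefficient of $t^{g-2}$ in $\Delta_K(t)$ is nonpositive, and it vanishes if and only if $K$ is the closure of a braid \eqref{eqn:braids} with $b\leq 3$.
\end{corollary}

The family $b=1$ consists of the pretzel knots $P(-2,3,2g-3)$ with $g\geq5$, on which the slopes $4g-2$ and $4g-1$ give lens spaces or small Seifert fibered spaces \cite{bleiler-hodgson}. For $g=5$ these slopes are known to be characterizing; see \cite{ss}. We obtain the same conclusion for infinitely many $g$.

\begin{corollary}\label{cor:characterizing}
Let $g\geq5$, and suppose that $r\in\{4g-2,4g-1\}$ is an odd prime power or twice an odd prime power. If $S^3_r(K)\cong S^3_r(P(-2,3,2g-3))$ as oriented manifolds, then $K=P(-2,3,2g-3)$.
\end{corollary}

\subsection{Organization}
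In \S\ref{sec:pA} we collect what we need about monodromies and their suspension flows. The Reeb flow is constructed in \S\ref{sec:reeb}. In \S\ref{sec:braids} we study the periodic orbits of the braids \eqref{eqn:braids}. Theorem \ref{thm:main} and its corollaries are proved in \S\ref{sec:proof}.

\section{Monodromies and suspension flows}\label{sec:pA}

Let $K$ be a hyperbolic, fibered, strongly quasipositive knot of genus $g$, with exterior $X$. The figure eight is not strongly quasipositive, so $g\geq2$. Orient the longitude $\lambda$ as the boundary of the fiber, and the meridian $\mu$ so that $\lk(\mu,K)=1$. Collapsing the boundary of the fiber to a point $p$ gives a closed surface $\hat S$, on which the monodromy is represented by a pseudo-Anosov map
\[ \psi:(\hat S,p)\to(\hat S,p). \]
By \emph{periodic points} of $\psi$ we always mean points other than $p$. An orbit of period $k$ determines a closed orbit $\gamma\subset X$ of the suspension flow with $\lk(\gamma,K)=k$, which we call a \emph{$\psi$-orbit}.

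Let $n$ be the number of prongs of the unstable foliation at $p$. Then $n\geq2$ and $c(K)=1/n$; this is a consequence of \cite{gabai-oertel}, and is stated in this form in \cite[Lemma 3.3]{bhs}. Equivalently, the prongs sweep out a single \emph{degeneracy curve}
\begin{equation}\label{eqn:degeneracy}
\delta=n\mu+\lambda
\end{equation}
on $\partial X$. If the other singularities have $n_1,\dots,n_m\geq3$ prongs, then the Euler--Poincar\'e formula \cite{flp} reads
\begin{equation}\label{eqn:ep}
n+\sum_{i=1}^m(n_i-2)=4g-2.
\end{equation}
We call $K$ \emph{extremal} if $n=4g-2$, or in other words if $m=0$.

Floer homology enters through the following result of Ni \cite{ni-fixed} and Ghiggini--Spano \cite{ghiggini-spano}, which generalizes \cite[Theorem 3.5]{bhs}; see also \cite[Proposition 2.9]{bs-traces}.

\begin{theorem}\label{thm:ffpf}
If $K$ is fixed-point-free, then $\psi$ has no fixed points in $\hat S\setminus\{p\}$.
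\end{theorem}

The next lemma is due to Schmalian--Sivek \cite[\S3]{ss} and Guo \cite{guo}. We include the short proof.

\begin{lemma}\label{lem:orientable}
If $K$ is fixed-point-free, then $n\neq4g-3$. If $K$ is extremal, then $\hat S\setminus\{p\}$ has a translation structure, with local coordinates $(x,y)$, in which
\[ D\psi=-\diag(e^{\kappa},e^{-\kappa}) \]
for some $\kappa>0$. In this case $\Delta_K(-e^\kappa)=0$.
\end{lemma}

\begin{proof}
If $n=4g-3$, then by \eqref{eqn:ep} there is exactly one singularity other than $p$, and $\psi$ must fix it.

If $n=4g-2$, then the unstable foliation is a line field on $\hat S\setminus\{p\}$, whose first Stiefel--Whitney class is fixed by $\psi^*$. This class vanishes because $\det(1-\psi^*)=\pm\Delta_K(1)$ is odd. The foliations therefore define a translation structure with $D\psi=\pm\diag(e^\kappa,e^{-\kappa})$. The prongs at $p$ point alternately inward and outward, and $\psi$ takes each to an adjacent one, so the sign is negative. Finally, $[dx]$ is an eigenvector of $\psi^*$ with eigenvalue $-e^\kappa$.
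\end{proof}

\begin{lemma}\label{lem:period-two}
If $K$ is extremal and fixed-point-free, then the coefficient of $t^{g-2}$ in $\Delta_K(t)$, normalized to have leading coefficient $1$, is minus the number of $\psi$-orbits of period two.
\end{lemma}

\begin{proof}
Let $N_2$ be the number of these orbits. The point $p$ has index $1$ for both $\psi$ and $\psi^2$, since neither map fixes a prong. Every other fixed point of $\psi^2$ has index $-1$, by Lemma \ref{lem:orientable}. The Lefschetz formula on $\hat S$ gives $\tr\psi_*=1$ and $\tr\psi_*^2=1+2N_2$ on $H_1(\hat S)$. The coefficient in question is $\frac12\big((\tr\psi_*)^2-\tr\psi_*^2\big)=-N_2$.
\end{proof}

A \emph{Conway sphere} is a sphere meeting $K$ transversely in four points. It is \emph{essential} if its intersection with $X$ is incompressible. We will recognize essential Conway spheres as follows.

\begin{lemma}\label{lem:essential}
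A Conway sphere with a $\psi$-orbit of odd period on each side is essential.
\end{lemma}

\begin{proof}
Let $\Gamma=\pi_1(X)/\langle\!\langle\mu^2\rangle\!\rangle$. We first show that $\gamma^2\neq1$ in $\Gamma$ for every $\psi$-orbit $\gamma$ of odd period. The group $\Gamma$ contains the fundamental group of the branched double cover $\Sigma(K)$ with index two. By \eqref{eqn:degeneracy}, the preimage of $\delta$ in the double cover of $X$ meets the filling slope twice. The suspended stable lamination is therefore essential in $\Sigma(K)$, and its leaves are $\pi_1$-injective \cite[Theorems 5.3 and 6.1]{gabai-oertel}. The preimage of $\gamma$ is a closed orbit representing $\gamma^2$, and some multiple of it is homotopic to an essential loop in a leaf. Hence $\gamma^2\neq1$.

Now suppose that the sphere is not essential. Then one of the two balls it bounds contains a disk separating the two arcs of $K$ in that ball, and cutting it into two smaller balls. If both arcs are unknotted in these smaller balls, then the complement of the tangle has fundamental group generated by two meridians. Its image in $\Gamma$ is generated by two involutions, and any word of odd length in them has square $1$. This is impossible, since the ball contains an orbit of odd period.

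If instead one of the arcs is knotted, then $K$ meets the complement of the corresponding smaller ball in an unknotted arc, because $K$ is prime. The orbit on the other side of the Conway sphere is then homotopic in $X$ to a power of $\mu$, so its square is again trivial in $\Gamma$.
\end{proof}

Finally, we recall Fried's criterion for cross sections \cite{fried-sections}; see also \cite[Expos\'e 14]{flp}. Here and below, punctures are blown up to boundary circles.

\begin{theorem}\label{thm:fried}
Let $M$ be the mapping torus of a pseudo-Anosov map of a compact surface. If a primitive class $u\in H^1(M;\Z)$ is positive on every closed orbit of the suspension flow, including those in $\partial M$, then $u$ is dual to a cross section of the flow. This cross section is the fiber of the fibration determined by $u$, and its return map is pseudo-Anosov, with invariant foliations cut out by those of the flow.
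\end{theorem}

\section{Reeb flows and periodic points}\label{sec:reeb}

Throughout this section, $K$ is as in \S\ref{sec:pA} and is extremal, so that $n=4g-2\geq6$.

A contact structure on $S^3$ has a global trivialization, unique up to homotopy. We use it to define the Conley--Zehnder index $\CZ(\gamma)$ and the rotation number $\rot(\gamma)$ of the linearized flow along a closed Reeb orbit $\gamma$, with one full turn counting as $1$. Closed orbits are allowed to be multiply covered. If $\gamma$ is nondegenerate then $|\CZ(\gamma)-2\rot(\gamma)|<1$, and if $\gamma$ is hyperbolic then $\CZ(\gamma)=2\rot(\gamma)$; see \cite{hwz-convex}. Our goal is the following.

\begin{proposition}\label{prop:reeb}
Let $N\geq4$, and let $L_N$ be the union of the $\psi$-orbits of period at most $N$. There is a nonempty $C^\infty$-open set of contact forms for the tight contact structure on $S^3$ such that each nondegenerate form in this set has the following properties, after an ambient isotopy:
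\begin{enumerate}
\item $K$ and the components of $L_N$ are closed Reeb orbits;
\item every closed Reeb orbit $\gamma$ with $\CZ(\gamma)\leq3$ covers a component of $L_N$, and satisfies $\CZ(\gamma)=\lk(\gamma,K)$.
\end{enumerate}
\end{proposition}

\subsection{Smoothing the monodromy}
Near $p$ we have polar coordinates $x+iy=re^{i\theta}$, with $0<r<r_*$ and $\theta\in\R/n\pi\Z$. Let $\omega=dx\wedge dy$. The function $H=\kappa xy$ has Hamiltonian vector field $(\kappa x,-\kappa y)$. By Lemma \ref{lem:orientable}, $\psi$ agrees near $p$ with the time-one flow of $H$ followed by a rotation $R$ of the cone. The boundary of the fiber is oriented in the direction of decreasing $\theta$, so \eqref{eqn:degeneracy} tells us that
\[ R(r,\theta)=(r,\theta-\pi). \]

Choose $r_1$ so small that $e^{10\kappa}r_1<r_*$, and that the disk $D=\{r\leq e^{\kappa}r_1\}$ contains no periodic point of period at most $N$. Let $\chi(r)\in[0,1]$ be a smooth function which equals $1$ for $r\geq r_1$ and vanishes for $r\leq2r_0$, for some $r_0>0$. By letting $\chi$ vary slowly as a function of $\log r$, we can make $r\chi'$ and $r^2\chi''$ as small as we like. We may thus assume that the derivative of the Hamiltonian vector field of $\chi H$ has the form
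\begin{equation}\label{eqn:linearization}
\chi\cdot\diag(\kappa,-\kappa)+E,\qquad \|E\|\leq\eta:=\tfrac1{10}.
\end{equation}

Let $\Phi^t$ be the flow of $\chi H$. It commutes with $R$, and it preserves each ray $\theta\in\frac\pi2\Z$, since $\chi H$ vanishes along these rays. Let $S$ be the complement in $\hat S$ of the disk $\{r<r_0\}$, and define $\phi:S\to S$ to be $R\circ\Phi^1$ on $\{r\leq e^{8\kappa}r_1\}$ and $\psi$ outside $D$. These definitions agree on the overlap. The map $\phi$ is an area-preserving diffeomorphism which equals $R$ near $\partial S$.

Interpolating linearly between $\chi$ and $1$ gives an isotopy to $\psi$ which is supported in $D$ and preserves the union of the rays. This identifies the mapping torus of $\phi$ with $X$, in such a way that $L_N$ consists of closed orbits and the closed orbits on $\partial X$ represent $\delta$.

\begin{lemma}\label{lem:short}
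If $\phi^k(z)=z$ with $1\leq k\leq4$, then the orbit of $z$ misses $D$.
\end{lemma}

\begin{proof}
Otherwise we may take $z\in D$. Then $\Phi^t(z)$ stays in $\{r\leq e^{5\kappa}r_1\}$ for $0\leq t\leq4$, so $\phi^k(z)=R^k\Phi^k(z)$. The flow preserves each of the rays $\theta\in\frac\pi2\Z$ and each sector between consecutive rays. But $R^k$ preserves none of them, because $k<n$.
\end{proof}

\subsection{The contact form}
We use a version of the Thurston--Winkelnkemper construction \cite{tw} in which the return map is exactly $\phi$. Near $\partial S$, set
\[ \vartheta=-\frac{\theta}{n\pi}\in\R/\Z,\qquad u=\operatorname{area}(\hat S)-\frac{n\pi r^2}{2}. \]
Then $\omega=du\wedge d\vartheta$ and $\phi(u,\vartheta)=(u,\vartheta+\frac1n)$, and $u=\operatorname{area}(S)$ along $\partial S$. Hence $\omega$ has a primitive $\nu$ which equals $u\,d\vartheta$ near $\partial S$.

The closed form $\phi^*\nu-\nu$ vanishes near $\partial S$. Since $\Delta_K(1)\neq0$, the map $\phi^*-1$ is invertible on $H^1(S,\partial S;\R)$. After adding to $\nu$ a closed form supported in the interior, we may therefore assume that $\phi^*\nu-\nu=df$, where $f$ vanishes near $\partial S$. For a large constant $T$, the contact form $d\tau+\nu$ on $S\times\R$ descends to a form $\alpha$ on
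\[ X=(S\times\R)\big/\big((z,\tau)\sim(\phi(z),\tau-T-f(z))\big). \]
Its Reeb field is $\partial_\tau$, with return map $\phi$. We write $t=\tau/(T+f(z))\in[0,1]$ on a fundamental domain.

Near $\partial X$, put $\vartheta'=\vartheta+t/n$ and $\rho^2=T-u/n$. Then $(\vartheta',t)\in(\R/\Z)^2$ are coordinates on $\partial X$, and
\begin{equation}\label{eqn:binding}
\alpha=n(T-\rho^2)\,d\vartheta'+\rho^2\,dt.
\end{equation}
A closed orbit on $\partial X$ is homologous to $\lambda$ plus $n$ times a $t$-circle, so by \eqref{eqn:degeneracy} the $t$-circles are meridians of $K$. We can therefore recover $S^3$ by gluing in a solid torus $V$ in which $(\rho,2\pi t)$ are polar coordinates on the meridian disks.

Formula \eqref{eqn:binding} extends $\alpha$ over $V$ as a smooth contact form, with Reeb field $\frac1T(\partial_t+\frac1n\partial_{\vartheta'})$. Every orbit in $V$, including the core $K$, is closed with minimal period $nT$. The contact structure $\xi=\ker\alpha$ is supported by the open book with binding $K$, so it is tight because $K$ is strongly quasipositive \cite{hedden}.

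\subsection{Rotation numbers}
For $z\in S$ and $t\in[0,1]$, let $A_t(z)$ be the matrix of $D\Phi^t(z)$ in the flat coordinates if $z\in D$, and let $A_t(z)=\diag(e^{\kappa t},e^{-\kappa t})$ otherwise. This is continuous in $(z,t)$, and $D\phi=-A_1$. Projection to $S$ identifies $\xi_{(z,t)}$ with $T_zS=\R^2$. Define
\[ \Theta_{(z,t)}:\xi_{(z,t)}\to\R^2,\qquad \Theta_{(z,t)}(v)=\Rot(\pi t)\,A_t(z)\,v, \]
where $\Rot(a)$ is counterclockwise rotation through the angle $a$. Since $\Theta_{(z,1)}=D\phi(z)$ and $\Theta_{(z,0)}$ is the identity, $\Theta$ is a continuous trivialization of $\xi|_X$.

\begin{lemma}\label{lem:trivialization}
The trivialization $\Theta$ is homotopic to the restriction of a global trivialization of $\xi$.
\end{lemma}

\begin{proof}
The two trivializations differ by a class in $H^1(X;\Z)$, so it is enough to compare them along a meridian. Consider the section $\partial_\rho$ of $\xi|_{\partial X}$, which is a positive multiple of $\partial_r$. On $V$, the planes of $\xi$ project isomorphically onto the tangent planes of the meridian disks, preserving orientation. Thus $\partial_\rho$ winds once along $\mu$ in any trivialization that extends over $V$.

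Along $\mu$ the coordinate $\vartheta'$ is constant, so $\theta=\theta_0+\pi t$. Moreover $A_t$ is the identity there. The vector $\Theta(\partial_r)$ therefore has argument $\theta_0+2\pi t$, and it also winds once.
\end{proof}

\begin{lemma}\label{lem:rotation}
The Reeb flow of $\alpha$ has the following properties.
\begin{enumerate}
\item There are constants $C_1,C_2>0$ such that, in any time $\tau\geq0$, the linearized flow turns every nonzero vector of $\xi$ through an angle of at least $C_1\tau-C_2$.
\item Every closed orbit $\gamma$ with $\rot(\gamma)\leq2$ is hyperbolic, covers a component of $L_N$, and satisfies $\CZ(\gamma)=\lk(\gamma,K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:trivialization}, we may measure angles over $X$ using $\Theta$. Follow a vector along a trajectory in $X$ for $k$ returns, letting $t$ run from $0$ to $k$. Its image under $\Theta$ is $\Rot(\pi t)w(t)$, where $w$ solves a linear differential equation whose coefficient matrix has the form \eqref{eqn:linearization}. The argument $a(t)$ of $w(t)$ therefore satisfies
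\[ a'\geq-\chi\kappa\sin(2a)-\eta. \]
In particular $a'\geq-\eta$ whenever $a\in[\frac\pi2,\pi]+\pi\Z$, so it takes time at least $\pi/(2\eta)$ for $a$ to cross one of these intervals downward. It follows that $a(k)-a(0)\geq-2\eta k-2\pi$. The vector thus turns through a total angle of at least
\begin{equation}\label{eqn:turning}
(\pi-2\eta)k-2\pi.
\end{equation}
On $\partial X$ the function $w$ is constant, so simple orbits there have rotation number $n/2$. The time-$nT$ flow is the identity on $V$, and so by continuity every simple orbit in $V$ has rotation number $n/2\geq3$. This proves (1).

Now suppose that $\rot(\gamma)\leq2$. Then $\gamma$ does not lie in $V$; let $k=\lk(\gamma,K)$. Applying \eqref{eqn:turning} to the iterates of $\gamma$ gives $\rot(\gamma)\geq k(\pi-2\eta)/2\pi$, whence $k\leq4$. By Lemma \ref{lem:short}, $\gamma$ covers a component of $L_N$, and $A_t$ is diagonal all along it. So $\gamma$ is hyperbolic and its unstable direction turns through exactly $k\pi$, which means that $\CZ(\gamma)=k$.
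\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reeb}]
The components of $L_N$ are hyperbolic orbits of $\alpha$, so they persist for all nearby contact forms. We claim that (2) holds for every nondegenerate form $\alpha'$ sufficiently close to $\alpha$, with $L_N$ replaced by its continuation.

By Lemma \ref{lem:rotation}(1), there is a time $T_0$ in which every vector turns through more than $2\pi$. The same is true for nearby forms, and for these forms the turning in times at most $T_0$ is uniformly bounded below. Hence there is a $T_1$, independent of $\alpha'$, which bounds the period of every closed orbit with rotation number less than $2$. This includes every orbit of index at most $3$.

Suppose that $\alpha_j\to\alpha$ are nondegenerate, and that $\gamma_j$ is a closed orbit of $\alpha_j$ of index at most $3$. Then a subsequence of the $\gamma_j$ converges to a closed orbit $\gamma$ of $\alpha$ with $\rot(\gamma)\leq2$. By Lemma \ref{lem:rotation}(2), $\gamma$ is nondegenerate and covers a component of $L_N$. For large $j$ in the subsequence, $\gamma_j$ is therefore the continuation of $\gamma$, and $\CZ(\gamma_j)=\CZ(\gamma)=\lk(\gamma,K)$. This proves the claim.

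It remains to make $K$ persist as well. Multiply $\alpha$ by a function which is $C^\infty$-close to $1$ and equals $1+\epsilon\rho^2$ near $K$, for a small $\epsilon\neq0$. Then $K$ is still an orbit, and its linearized return map is a small nontrivial rotation. Every form close enough to this new one has an orbit $C^1$-close to $K$, and an ambient isotopy carries the continuation of $K\cup L_N$ back to $K\cup L_N$.
\end{proof}

\section{Three-braids and linking numbers}\label{sec:braids}

Let $\beta$ be a 3-braid whose closure $K$ is a knot, and let $A$ be its axis, with meridian $\mu_A$ and longitude $\lambda_A$. Since $\beta$ permutes its three strands cyclically, it is not reducible. If it is periodic then $K$ is a torus knot or the unknot. Otherwise it is pseudo-Anosov, and Murasugi's normal form \cite{murasugi} says that it is conjugate to
\begin{equation}\label{eqn:murasugi}
(\sigma_1\sigma_2)^{3d}\cdot\sigma_2^{-1}\sigma_1^{a_1}\cdots\sigma_2^{-1}\sigma_1^{a_b},
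\end{equation}
where $b\geq1$ and the $a_i\geq0$ are not all zero. Conversely, all such braids are pseudo-Anosov.

By the Euler--Poincar\'e formula, the invariant foliations have one prong at each puncture and at the boundary of the disk, and no other singularities. The alternating word in \eqref{eqn:murasugi} has fractional Dehn twist coefficient zero, so $\beta$ has coefficient $d$. In other words, the degeneracy curve of its suspension flow on $\partial N(A)$ is $\mu_A+d\lambda_A$. The braids \eqref{eqn:braids} are exactly those with $d=2$.

\begin{lemma}\label{lem:burau}
Suppose that the closure $K$ of $\beta=\beta(a_1,\dots,a_b)$ is a knot, and let $k\geq1$. Among the closed orbits $\gamma$ of the suspension flow of $\beta$ with $\lk(\gamma,A)=k$, including multiple covers and boundary orbits, the minimum of $\lk(\gamma,K)$ is $k(6-b)$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the reduced Burau representation. The twisted Lefschetz formula \cite{fried-twisted,matsuoka} says that
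\begin{equation}\label{eqn:lefschetz}
-\tr\mathcal B(\beta^k)=\sum\operatorname{ind}(\gamma)\,t^{\lk(\gamma,K)},
\end{equation}
where the sum is over the fixed point classes of the $k$th power of the pseudo-Anosov map, and $\gamma$ is a corresponding closed orbit.

An interior fixed point has index $-1$ if the unstable line field is orientable along its orbit, and index $+1$ otherwise. The fixed points on an invariant one-pronged boundary circle form one class of index $-1$, and the line field is orientable along a pushoff of the corresponding orbit. Orientability along $\gamma$ depends only on the homology class of $\gamma$ in the exterior of $K\cup A$, that is, on $k$ and $\lk(\gamma,K)$. So there is no cancellation in \eqref{eqn:lefschetz}.

Writing $s=-t$, we have $\mathcal B((\sigma_1\sigma_2)^6)=s^6I$ and
\[ \mathcal B(\sigma_1)=\begin{pmatrix}s&1\\0&1\end{pmatrix},\qquad \mathcal B(\sigma_2^{-1})=\begin{pmatrix}1&0\\1&s^{-1}\end{pmatrix}. \]
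When we expand the trace of the product, the lowest power of $s$ arises exactly once, by choosing the lower right entry of every factor. Thus
\begin{equation}\label{eqn:lowest}
\tr\mathcal B(\beta^k)=s^{k(6-b)}+(\text{terms of higher degree}),
\end{equation}
and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:converse}
If $b\leq4$ and the closure $K$ of $\beta(a_1,\dots,a_b)$ is a knot, then $K$ is a hyperbolic positive braid knot with $c(K)=\frac{1}{4g(K)-2}$.
\end{proposition}

\begin{proof}
The braid $(\sigma_1\sigma_2)^6$ is a product of four half twists. Conjugation by a half twist exchanges $\sigma_1$ and $\sigma_2$, and the product of a half twist with either $\sigma_i^{-1}$ is positive. Since $b\leq4$, the braid can be written as a positive word. In particular $K$ is strongly quasipositive.

By Lemma \ref{lem:burau}, the class $\lk(\cdot,K)$ is positive on every closed orbit of the suspension flow of the braid. Theorem \ref{thm:fried} provides a dual cross section, whose boundary consists of a longitude of $K$ and three meridians of $A$. Each of these meridians meets the degeneracy curve $\mu_A+2\lambda_A$ twice, so collapsing them produces regular points of the invariant foliations. We obtain a pseudo-Anosov representative of the monodromy of $K$ without interior singularities. Hence $K$ is hyperbolic, and it is extremal by \eqref{eqn:ep}.
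\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

We will use the following case of the existence theorem for finite energy foliations, due to Hofer, Wysocki, and Zehnder \cite{hwz-foliations}. The foliations which arise in this case are described in \cite{dphks}, where they are called \emph{weakly convex}.

\begin{theorem}\label{thm:hwz}
There is a $C^\infty$-dense set of nondegenerate contact forms for the tight contact structure on $S^3$ with the following property. If every closed Reeb orbit has index at least $2$, then there is a nonempty finite set of simple closed orbits, called binding orbits, each unknotted with self-linking number $-1$ and index $2$ or $3$, such that:
\begin{enumerate}
\item each binding orbit of index $2$ bounds two disks whose interiors are transverse to the flow and whose union is an embedded sphere, and there is a binding orbit of index $3$ on each side of this sphere;
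\item if no binding orbit has index $2$, then there is a single binding orbit, and it is the binding of an open book whose pages are disks transverse to the flow.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} will follow from a statement which makes no assumption about Conway spheres.

\begin{theorem}\label{thm:dichotomy}
Let $K$ be a hyperbolic, strongly quasipositive, fixed-point-free knot of genus $g$ with $c(K)=\frac1{4g-2}$. Then at least one of the following holds:
\begin{enumerate}
\item some $\psi$-orbit of period two lies on an essential Conway sphere for $K$;
\item $K$ is the closure of a braid $\beta(a_1,\dots,a_b)$ with $b\leq4$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that (1) fails. For each $N\geq4$, choose a contact form which satisfies both Proposition \ref{prop:reeb} and Theorem \ref{thm:hwz}. By Theorem \ref{thm:ffpf}, every $\psi$-orbit has period at least two. Proposition \ref{prop:reeb} then implies that every closed Reeb orbit has index at least $2$, and that the binding orbits of index $2$ and $3$ are $\psi$-orbits of period $2$ and $3$, respectively.

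Suppose that there is a binding orbit of index $2$. It has linking number $2$ with $K$. Since $K$ is a Reeb orbit, it meets each of the two transverse disks with a constant sign, and hence in exactly two points. The union of these disks is a Conway sphere with a $\psi$-orbit of period three on each side. It is essential by Lemma \ref{lem:essential}, contrary to our assumption.

So there is a single binding orbit $A$, of period three, and every other closed Reeb orbit is a closed braid with axis $A$. All of these orbits cross the pages in the same direction. As $\lk(K,A)=3$, it follows that they all link $A$ positively, and that $K$ is the closure of a 3-braid $\beta$ with axis $A$. This braid is pseudo-Anosov because $K$ is hyperbolic, so we may write it in the form \eqref{eqn:murasugi}.

The orbit $A$ may depend on $N$, but there are only finitely many $\psi$-orbits of period three. Fix one which occurs for arbitrarily large $N$. Then
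\begin{equation}\label{eqn:positive}
\lk(\gamma,A)>0\quad\text{for every $\psi$-orbit }\gamma\neq A.
\end{equation}

We now show that $d=2$. Blow up the suspension flow of $\psi$ along $A$ to get a flow on the exterior of $K\cup A$. The unstable direction along $A$ makes $\frac32$ turns relative to the global trivialization of $\xi$. Since $A$ has self-linking number $-1$, it makes $\frac32-1=\frac12$ of a turn relative to the Seifert framing. The closed orbits on $\partial N(A)$ therefore represent
\[ \mu_A+2\lambda_A, \]
and link $A$ once. The closed orbits on $\partial N(K)$ represent $n\mu+\lambda$, and link $A$ three times. Together with \eqref{eqn:positive}, this shows that $\lk(\cdot,A)$ is positive on every closed orbit. By Theorem \ref{thm:fried}, this flow is also the suspension flow of the pseudo-Anosov representative of $\beta$. Comparing degeneracy curves on $\partial N(A)$ gives $d=2$.

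Finally, every closed orbit of this flow links $K$ at least twice. This holds in the interior by Theorem \ref{thm:ffpf}, and the boundary orbits link $K$ either $n$ or $6$ times. Lemma \ref{lem:burau} with $k=1$ now gives $6-b\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The equivalence follows from Theorem \ref{thm:dichotomy} and Proposition \ref{prop:converse}. If $K$ is not extremal, then $n\leq4g-4$ by \eqref{eqn:ep} and Lemma \ref{lem:orientable}, and so $c(K)=1/n\geq\frac{1}{4g-4}$.
\end{proof}

\begin{remark}\label{rmk:trees}
The first alternative in Theorem \ref{thm:dichotomy} cannot be omitted. If a hyperbolic knot bounds a plumbing of positive Hopf bands along a tree, then its monodromy comes from Thurston's construction \cite{thurston}. The complement of the cores of the bands is a collar of the boundary, so there are no interior singularities and the knot is extremal. Star-shaped trees with many arms give examples which are Montesinos knots of large bridge number.
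\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:alexander}]
The coefficient is nonpositive by Lemma \ref{lem:period-two}. If it vanishes, then there are no orbits of period two, and so $K$ is the closure of some $\beta=\beta(a_1,\dots,a_b)$ with $b\leq4$ by Theorem \ref{thm:dichotomy}. For such a knot, Burau's formula reads
\[ (1+t+t^2)\,t^g\Delta_K(t)=1-\tr\mathcal B(\beta)+t^{2g+2}. \]
Combining this with \eqref{eqn:lowest} gives
\begin{equation}\label{eqn:series}
\frac{t^g\Delta_K(t)}{1-t}=\frac{1}{1-t^3}-(-t)^{6-b}+O(t^{7-b}).
\end{equation}
So the coefficient of $t^{g-2}$ in $\Delta_K(t)$ is $-1$ if $b=4$, and $0$ if $b\leq3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:characterizing}]
Let $P=P(-2,3,2g-3)$, which is the closure of $\beta(2g-9)$, and let $Y=S^3_r(P)$. The manifold $Y$ is irreducible, atoroidal, and Seifert fibered \cite{bleiler-hodgson}, and it is an L-space \cite{osz-lens}. Hence $K$ is an L-space knot.

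We first show that $K$ has genus $g$. For an L-space knot $J$ with torsion coefficients $t_i(J)$, and for $0\leq i<r$, the correction terms of the surgery are \cite{osz-rational}
\[ d(S^3_r(J),i)=\frac{(2i-r)^2-r}{4r}-2t_{\min(i,r-i)}(J). \]
The homeomorphism acts on $\mathrm{spin}^c$ structures by an affine bijection $i\mapsto ui+v$ of $\Z/r\Z$. It commutes with conjugation, so $2v=0$. If $v=r/2$, then comparing correction terms at $i=0$ gives $r/4\in2\Z$, which is false. So $v=0$, and comparing them at $i=1$ gives $u^2\equiv1\pmod r$. Our hypothesis on $r$ then forces $u\equiv\pm1$. Therefore $t_i(K)=t_i(P)$ for $0\leq i\leq r/2$. An L-space knot $J$ has $t_i(J)=0$ exactly when $i\geq g(J)$, so $g(K)=g$ and $\Delta_K=\Delta_P$. By Proposition \ref{prop:converse} and Lemma \ref{lem:orientable}, this polynomial has a root off the unit circle, and so $K$ is not a torus knot.

Suppose that $K$ is a satellite. The companion torus must compress in $Y$, and $Y$ is irreducible. By work of Gabai and Scharlemann \cite{gabai-tori,gabai-bridge,scharlemann}, the pattern is then the closure of a braid
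\[ (\sigma_j\cdots\sigma_1)(\sigma_{w-1}\cdots\sigma_1)^m,\qquad w\geq2,\quad 0\leq j\leq w-2, \]
and the slope satisfies $r\leq mw+j+1$. Since $r>0$, we have $m\geq0$. The genus formula for satellites gives $2g-1\geq w+m(w-1)+j$, and so
\[ 4g-2\geq2w+mw+2j>r, \]
a contradiction.

Thus $K$ is hyperbolic. As an L-space knot, it is fibered \cite{ni-fibered}, strongly quasipositive \cite{hedden}, and fixed-point-free. If $K$ were not extremal, then we would have $n\leq4g-4$, and $\psi$ would have an interior singularity. The slope $r$ would meet $\delta$ at least twice, so the suspended stable lamination would be essential in $Y$ \cite{gabai-oertel}. It would also be genuine, because of the singularity. Lens spaces and small Seifert fibered spaces have no such laminations \cite{gabai-oertel,brittenham}, so $K$ is extremal.

The nonzero coefficients of $\Delta_K$ are alternately $1$ and $-1$ \cite{osz-lens}, and the first two occur in degrees $g$ and $g-1$. The coefficient of $t^{g-2}$ is therefore nonnegative, and Corollary \ref{cor:alexander} shows that $K$ is the closure of $\beta(a_1,\dots,a_b)$ with $b\leq3$. Moreover, every coefficient of the series \eqref{eqn:series} must be $0$ or $1$. This excludes $b=3$, for which $t^3$ has coefficient $2$, and $b=2$, for which $t^4$ has coefficient $-1$. Hence $b=1$, and since $K$ has genus $g$ we conclude that $K=P$.
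\end{proof}

\end{document}
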